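\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathfrak H}\newcommand{\cc}{\mathbf c}
\newcommand{\cS}{\mathcal S}\newcommand{\cE}{\mathcal E}
\newcommand{\ph}{\varphi}\newcommand{\tV}{\widetilde V}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\SC}{SC}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
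\begin{document}

\title{One relation among special cycles and the modularity of generating series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a quadratic space over a totally real field, of signature $((m,2)^{d_+},(m+2,0)^{d-d_+})$. Kudla deduced the modularity of the Chow group valued generating series for special cycles from the Bloch-Beilinson conjecture. We show that much less is needed. Suppose that the special cycles of codimension $d_+$ satisfy a single nontrivial linear relation, of any shape and level, for a single space of dimension at least $\dim V+14$ with the same indefinite places. Then the genus one series for $V$ are quasimodular, and for $m\le2$ the series of every genus are modular. For arbitrary $m$, modularity in every genus and at every level follows from finitely many relations among the coefficients of one genus one series. The case $d_+=d$ is included.
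\end{abstract}

\maketitle

\section{Introduction}

This note asks how much one has to know about Chow groups in order to conclude that the generating series for special cycles are modular. Let $F$ be a totally real field of degree $d\ge2$ with ring of integers $O$, and let $V$ be a quadratic space over $F$ of signature
\begin{equation}\label{sig}
((m,2)^{d_+},(m+2,0)^{d-d_+}),\qquad m\ge1,\quad 1\le d_+\le d.
\end{equation}
Let $S=(S_K)$ be the associated tower of Shimura varieties. For $1\le n\le m$, Kudla \cite{K} attaches a class $Z(T,\ph)$ in $\CH^{nd_+}(S)=\varinjlim_K\CH^{nd_+}(S_K)\otimes\C$ to a totally positive semi-definite $T\in\mathrm{Sym}_n(F)$ and a Schwartz function $\ph\in S(V(\A_f)^n)$. The formal series
$$\phi_n(\tau,\ph)=\sum_T Z(T,\ph)\,q^T$$
is expected to be a Hilbert-Siegel modular form of parallel weight $\kappa=\frac m2+1$.

Its image in cohomology is modular by work of Kudla and Millson \cite{KM}. Over $\Q$, the statement in the Chow group is a theorem of Borcherds \cite{Bo}, Zhang \cite{Zh}, and Bruinier and Westerholt-Raum \cite{BR}. For $d_+=1$, Yuan, Zhang and Zhang \cite{YZZ} proved it for $n=1$ and reduced the general case to convergence. Convergence theorems of this kind were recently obtained by Pollack \cite{Po} for groups of tube type over $\Q$, and by Raum \cite{Rm} for unitary groups over CM fields. See \cite{GT} for a survey.

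For $d_+>1$ there is no known general source of rational equivalences between special cycles. Assuming the Bloch-Beilinson conjecture on the injectivity of Abel-Jacobi maps, Kudla \cite[Theorem~1.1]{K} proved modularity for $d_+<d$ and all $n$. Maeda \cite{Ma} independently proved a version that uses the conjecture only in codimension $d_+$, but assumes convergence when $n>1$. In both arguments the conjecture supplies every required relation, at every level. We will see that one relation, of arbitrary shape, already forces most of this structure.

Write $\Omega_t=\{x\mid Q(x)=t\}$, and let $\cc\in\CH^{d_+}(S)$ be the top Chern class of the co-tautological bundle, so that $Z(0,\ph)=\ph(0)\cc$.

\begin{defn}
A space $\tV$ as in \eqref{sig} \emph{admits a special relation} if
\begin{equation}\label{rel}
\sum_{t\in\mathcal T}Z(t,\Phi_t)\ \in\ \C\cdot\cc
\end{equation}
for some nonempty finite set $\mathcal T$ of totally positive elements of $F$ in distinct square classes, and some even functions $\Phi_t\in S(\tV(\A_f))$ with $\Phi_t|_{\Omega_t(\A_f)}\neq0$.
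\end{defn}

The conditions on $\mathcal T$ and $\Phi_t$ only exclude the trivial identities that come from $Z(a^2t,\Phi)=Z(t,\Phi(a\,\cdot))$. Thus, if there is no special relation, the weighted special cycles of codimension $d_+$ are as linearly independent as their definition allows.

In the next two theorems, $\tV$ is any space as in \eqref{sig}, over the same field and indefinite at the same places as $V$, with
$$\dim\tV\ \ge\ \dim V+14.$$

\begin{theo}\label{thmA}
Suppose that $\tV$ admits a special relation.

{\rm(i)} For every $\ph\in S(V(\A_f))$, the series $\phi_1(\tau,\ph)$ converges and is a quasimodular Hilbert form of weight $\kappa$.

{\rm(ii)} If $m\le2$, then $\phi_n(\tau,\ph)$ is modular for all $n$ and all $\ph$.
\end{theo}

For larger $m$, finitely many prescribed relations remove the quasimodular terms. Put $\tilde\kappa=\frac12\dim\tV$, and write $a_t(f)$ for the Fourier coefficients of $f$.

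\begin{theo}\label{thmB}
There are a principal congruence subgroup $\Gamma\subset\SL_2(O)$, a $\Gamma$-invariant function $\tilde\ph\in S(\tV(\A_f))$ and a number $X_0$ with the following property. Suppose that
\begin{equation}\label{test}
\sum_{\tr t\le X_0}c_t\,Z(t,\tilde\ph)=0\quad\text{whenever}\quad\sum_{\tr t\le X_0}c_t\,a_t(f)=0\ \text{ for all }f\in M_{\tilde\kappa}(\Gamma).
\end{equation}
Then $\phi_n(\tau,\ph)$ is modular for all $n$ and all $\ph\in S(V(\A_f)^n)$.
\end{theo}

Condition \eqref{test} asks for the vanishing of finitely many cycles of codimension $d_+$ on one variety. When $d_+<d$, they are homologically trivial by \cite[\S5.3]{K}, and the variety has $H^{2d_+-1}=0$ by \cite[\S3.1]{Ma}. So the Bloch-Beilinson conjecture implies \eqref{test}, and Theorem~\ref{thmB} contains Kudla's theorem.

The hypothesis of Theorem~\ref{thmA} is the weakest possible, in the sense of part (i) of the following corollary.

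\begin{cor}\label{cor}
Fix $F$ and the set of indefinite places.

{\rm(i)} The series $\phi_1$ is quasimodular for all $V$ if and only if spaces of arbitrarily large dimension admit a special relation.

{\rm(ii)} Either all the series $\phi_n$ are modular for all $V$ with $m\le2$, or no space of dimension at least $18$ admits a special relation.
\end{cor}

Part (ii) applies to the $0$-cycles on quaternionic Shimura surfaces that motivated \cite{K}, for which $d_+=d=2$.

\begin{rem}
(i) We do not prove that a special relation exists when $d_+>1$, so the unconditional conjecture is not settled here.

(ii) For $m>2$ we also do not prove that an \emph{arbitrary} special relation gives modularity. The difficulty is that a given relation may be satisfied by quasimodular forms as well.

(iii) Proposition~\ref{higher} shows, with no hypothesis, that modularity in genus one implies modularity in every genus. This removes the convergence assumption from \cite{YZZ} and \cite{Ma}. For $d_+=1$ it makes modularity unconditional, as anticipated in the introduction of \cite{Rm}.
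\end{rem}

The proofs develop the embedding trick of \cite{YZZ} and \cite{K}: we pull back all Hecke translates of the given relation. Section~\ref{s2} fixes notation. In Section~\ref{s3} we choose translates, in the manner of Kneser's neighboring lattices \cite{Kn}, whose pullbacks express any special cycle of large height through cycles of smaller height. This gives finite dimensionality and convergence, at a cost of $6$ dimensions. In Section~\ref{s4} we spend $8$ more to show that the $\SL_2(F)$-translates of the generating series span a vector bundle of finite rank. Section~\ref{s5} shows that finite rank implies quasimodularity. Section~\ref{s6} passes to higher genus, and Section~\ref{s7} assembles the proofs.

\section{Special cycles and systems of Fourier series}\label{s2}

Write $\A_f$ for the finite ad\`eles of $F$, $\sigma_j$ for its real embeddings, $Q(x)=\frac12(x,x)$, and $T[a]={}^taTa$. We use three properties of special cycles.

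First \cite[\S5.1]{K}, $Z(T,\ph)$ is linear in $\ph$, depends only on the restriction of $\ph$ to $\Omega_T(\A_f)$, and is equivariant for $\SO(V)(\A_f)$. For $a\in\GL_n(F)$,
\begin{equation}\label{lin}
Z(T[a],\ph)=Z(T,\ph(\cdot\,a)),\qquad Z(\diag(0,T'),\ph)=\cc\cdot Z(T',\ph(0,\cdot)).
\end{equation}
We write $\SC(V)\subset\CH^{d_+}(S)$ for the span of the classes $Z(t,\ph)$.

Second \cite[\S6.3]{K}, let $U$ be totally positive, with theta series $\theta(\tau,\ph^0)$. Pullback from the Shimura variety of $V\oplus U$ to that of $V$ satisfies
\begin{equation}\label{pull}
\iota^*\phi_1(\tau,\ph\otimes\ph^0)=\phi_1(\tau,\ph)\,\theta(\tau,\ph^0).
\end{equation}

Third, let $y_0\in V^{n-1}$ have totally positive definite matrix $T_2=Q(y_0)$. Put $V'=y_0^\perp$, $G=\mathrm{GSpin}(V)$ and $G'=\mathrm{GSpin}(V')$. For $K$-invariant $\ph$, the description of weighted cycles by natural cycles \cite[\S10]{K} gives the finite sum
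\begin{equation}\label{push}
Z(\diag(t,T_2),\ph)=\sum_{h\in G'(\A_f)\backslash G(\A_f)/K}\iota_{h*}\,Z_{V'}\bigl(t,\ \ph(h^{-1}\cdot,\,h^{-1}y_0)\bigr),
\end{equation}
where $\iota_h$ is the natural map from the Shimura variety of $V'$, translated by $h$.

Kudla takes $V$ anisotropic, but these properties do not use properness. As in \cite[\S2]{K}, tuples whose span is not totally positive contribute zero. Then \eqref{lin} and \eqref{push} follow from the definitions, and \eqref{pull} is the excess intersection formula: a special subdomain either meets the smaller domain transversally, contains it, or misses it.

Let $\omega$ be the Weil representation on $\cS=S(V(\A_f))$. A \emph{system} is a linear map $\Theta$ from $\cS$ to the holomorphic functions on $\HH^d$. We regard $\Theta(\tau)$ as an element of the algebraic dual $\cS^*$. The group $\SL_2(F)$ acts on systems on the right by
$$(\Theta|\gamma)(\tau,\ph)=j(\gamma,\tau)^{-\kappa}\,\Theta(\gamma\tau,\omega(\gamma)\ph),\qquad j(\gamma,\tau)=\prod_j(c_j\tau_j+d_j).$$
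For odd $m$, each factor depends on a metaplectic lift of $\gamma$, but the product does not. On sufficiently small principal congruence subgroups we use the standard splitting. Let $B$ be the upper triangular subgroup, generated by the unipotent elements $n(b)$ and by $m(a)=\diag(a,a^{-1})$.

If $\lambda$ is a linear functional on the Chow group and $\lambda\circ\phi_1$ converges, then it is a $B(F)$-invariant system, by the first property. A system is \emph{modular} if it is $\SL_2(F)$-invariant. It is \emph{quasimodular} if there are finitely many systems $\Theta^{(\nu)}$, $\nu\in\mathbb Z_{\ge0}^d$, with
\begin{equation}\label{qm}
\Theta|\gamma=\sum_\nu\Theta^{(\nu)}\prod_j\Bigl(\frac{c_j}{c_j\tau_j+d_j}\Bigr)^{\nu_j}\qquad\text{for all }\gamma\in\SL_2(F).
\end{equation}
We apply these words to $\phi_1$ if $\lambda\circ\phi_1$ converges absolutely and has the property for every $\lambda$. Modularity of $\phi_n$ is defined in the same way with $\Sp_n(F)$.

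A quasimodular form for a congruence subgroup $\Gamma$ is a holomorphic function $f$ satisfying the analogue of \eqref{qm} for $\gamma\in\Gamma$. If $\nu$ is maximal with $f^{(\nu)}\ne0$, then $f^{(\nu)}$ is a modular form of weight $(\kappa-2\nu_j)_j$. A nonzero Hilbert modular form either has all weights positive or is a constant of weight zero \cite{Fr}. By Koecher's principle no condition at the cusps is needed. Hence the quasimodular forms of given weight for $\Gamma$ form a finite dimensional space.

\begin{lem}\label{cancel}
Let $U$ be totally positive. If $\phi_1$ converges, or is modular, for $V\oplus U$, then the same holds for $V$.
\end{lem}

\begin{proof}
This is the cancellation step of \cite[\S\S7--8]{K}. Fix $\varepsilon>0$, and let $\ph^0$ be the characteristic function of a small lattice. Then the nonconstant terms of $\theta(\tau,\ph^0)$ have absolute sum less than $1$ when all $\mathrm{Im}\,\tau_j\ge\varepsilon$. So its formal inverse converges absolutely there, and \eqref{pull} gives convergence. Since $\theta$ is a modular system, \eqref{pull} also gives modularity.
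\end{proof}

\section{From one relation to many}\label{s3}

\begin{prop}\label{finite}
Suppose that $\dim V\ge5$, that $U$ is totally positive with $\dim U\ge6$, and that $\tV=V\oplus U$ admits a special relation. Then $\SC(V)^K$ is finite dimensional for every compact open $K\subset\SO(V)(\A_f)$, and $\phi_1$ converges absolutely.
\end{prop}

\subsection{Heights}
Choose a lattice $L\subset V$ with $Q(L)\subset O$, and an orthogonal decomposition $U=F\epsilon_1\oplus F\epsilon_2\oplus U'$ with $Q(\epsilon_i)\in O$. Since $\dim U'\ge4$, every totally positive element of $O$ is represented by $U'$, hence by a maximal integral lattice in $U'$. Such lattices form finitely many classes. So there is one free lattice $M'\subset U'$ representing all these elements. Put $M=O\epsilon_1+O\epsilon_2+M'$.

Shrinking $K$, we may assume that $K=\prod K_p$ stabilizes $L$. Choose a finite set $\Sigma$ of primes that contains those above $2$ and generates the class group. Enlarge it so that, for $p\notin\Sigma$:
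\begin{itemize}
\item $L_p$ and $M_p$ are unimodular, and $K_p=\SO(L_p)$;
\item every $t\in\mathcal T$ is a unit at $p$;
\item every $\Phi_t$ has the characteristic function of $L_p\oplus M_p$ as its factor at $p$.
\end{itemize}

Let $\|\cdot\|_p$ be the norm with unit ball $L_p$. For $x\in V(\A_f)$ with $Q(x)\in F$ totally positive, put
$$\|x\|=\prod_p\|x\|_p,\qquad H(x)=\Nm(Q(x))\,\|x\|^2,\qquad [x]=Z(Q(x),1_{Kx}).$$
Here $Kx$ is compact and open in $\Omega_{Q(x)}(\A_f)$. Both $H(x)$ and $[x]$ depend only on the orbit $F^\times Kx$. The classes $[x]$ and $\cc$ span $\SC(V)^K$.

Every such $x$ has an $F^\times$-multiple that is \emph{reduced}. By this we mean that it lies in $\hat L$, it is primitive outside $\Sigma$, its component $x_\Sigma$ lies in a fixed compact subset of $\prod_{p\in\Sigma}(V_p\setminus0)$, and $\sigma_jQ(x)\asymp H(x)^{1/d}$ for all $j$.

For $p\notin\Sigma$, the group $K_p$ is transitive on primitive vectors of given norm. For $p\in\Sigma$, the map $Q$ is a submersion on $V_p\setminus0$, and $\SO(V_p)$ is transitive on its fibers. By compactness, for reduced $x$ the orbit $K_\Sigma x_\Sigma$ contains a ball of fixed radius around $x_\Sigma$ in its fiber, and has bounded volume for the measure $|dx/dQ|$. In particular, there are $O(H)$ orbits $F^\times Kx$ of height at most $H$.

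\begin{lem}\label{descent}
There are $c,C>0$ with the following property. If $H(x)=X^d$ is large, then $[x]$ is a linear combination of $\cc$ and of classes $[y]$ with $H(y)\le(1-cX^{-2/5})H(x)$. The absolute values of the coefficients have sum at most $X^C$.
\end{lem}

The lemma implies the proposition. Indeed, $\SC(V)^K$ is then spanned by $\cc$ and the finitely many $[x]$ of bounded height. Bounded height is reached in $O(X^{2/5})$ steps, so $[x]$ has norm at most $\exp O(X^{2/5}\log X)$. For fixed $K$-invariant $\ph$, the orbits occurring in $Z(t,\ph)$ have $X\ll\tr t$. Thus $Z(t,\ph)$ has norm at most $\exp O((1+\tr t)^{1/2})$, and the series converges. The rest of this section proves the lemma.

\subsection{Normalizing the relation}
For each $p$ choose isotropic vectors $e,f\in V_p$ with $(e,f)=1$, lying in $L_p$ when $p\notin\Sigma$. Let $V_0$ be their orthogonal complement in $V_p$, and let $W=V_0\oplus U_p$. We use the same letters for products over $p$, and write vectors of $\tV$ as
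$$v=\ell f+\mu e+w+u',\qquad w\in V_0,\ u'\in U.$$

For $v\in\tV_\Sigma$ with $Q(v)=t\in\mathcal T$ and $\Phi_t(v)\ne0$, put $h(v)=\Nm(t)\,|\ell|_\Sigma^2$. These $v$ form a nonempty compact open subset of a union of quadrics. So $h$ attains a positive maximum, say at a vector of norm $t_0$. Rescale $e$ and $f$ at $\Sigma$ so that this vector has $\ell=1$. Then
\begin{equation}\label{top}
h(v)\le\Nm(t_0)\quad\text{for all such }v,
\end{equation}
and $\Phi^\flat(z)=\Phi_{t_0}\bigl(f+(t_0-Q(z))e+z\bigr)$ is a nonzero Schwartz function on $W_\Sigma$.

We may translate \eqref{rel} by the stabilizer of $e$ in $\SO(\tV_\Sigma)$. This preserves $\ell$ and \eqref{top}, and it acts on $\Phi^\flat$ through $\SO(W_\Sigma)\ltimes W_\Sigma$. We claim that, for each primitive $u_0\in M_\Sigma$, some translate satisfies
\begin{equation}\label{radon}
I(u_0):=\int_{V_{0,\Sigma}}\int_{F_\Sigma}\Phi^\flat(w+\eta u_0)\,d\eta\,dw\ \neq\ 0.
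\end{equation}
Choose $z^*\in W_\Sigma$, with all components anisotropic, at which the Fourier transform of $\Phi^\flat$ is nonzero. The space $u_0^\perp\cap U_p$ contains a nondegenerate space of dimension $4$, so it represents $Q(z_p^*)$. By Witt's theorem we may rotate so that $z^*$ is orthogonal to $V_0+F_\Sigma u_0$. Then $\Phi^\flat$ has nonzero integral over some coset of this subspace, and a translation gives \eqref{radon}.

For each translate, $I$ is locally constant in $u_0$. So finitely many translates suffice for all primitive $u_0$, and we may assume $|I(u_0)|\gg1$. All constants below are uniform over these translates.

\subsection{A Hecke translate}
Let $x$ be reduced, with $H(x)=X^d$ large, and put $\delta=X^{-2/5}$. Fix a positive integer $D$ that is highly divisible by the primes in $\Sigma$. The conditions imposed on $D$ below do not depend on $x$.

Choose $\beta\in DO$ with $\sigma_j\beta=\bigl(\sigma_j(Q(x)/t_0)/(1-\delta)\bigr)^{1/2}+O(1)$, and put $s=\beta^2t_0-Q(x)$. Then $s\in O$, and
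\begin{equation}\label{size}
\sigma_j(s/\beta^2t_0)=\delta\,(1+o(1)),\qquad\sigma_js\asymp X^{3/5}.
\end{equation}
Let $b=\lceil X^{3/20}\rceil$. By the choice of $M'$ there is a vector $u_0\in\epsilon_1+b\epsilon_2+M'$ with $Q(u_0)=s$. It is primitive in $M$. We use a translate of the relation for which $|I(u_0)|\gg1$.

Each $M'$-coordinate of $u_0$ has conjugates of size $O(b^2)$. So it can be written $\alpha_i+\alpha_i'b$, with $\alpha_i,\alpha_i'\in O$ of size $O(b)$. In coordinates $v_i$ on $M$, the line $Fu_0$ is therefore cut out by the integral linear forms
\begin{equation}\label{forms}
v_2-bv_1,\qquad v_i-\alpha_iv_1-\alpha_i'v_2\quad(i\ge3),
\end{equation}
whose coefficients are $O(b)$.

Write $x=k(f+Q(x)e)$, where $k\in\SO(V)(\A_f)$ is integral outside $\Sigma$ and lies in a fixed compact set at $\Sigma$. Let $\Delta$ be the isometry that multiplies $e$ by $\beta$ and $f$ by $\beta^{-1}$, and fixes $W$. Let $E$ be the Eichler transformation
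$$e\mapsto e,\qquad f\mapsto f+u_0-se,\qquad z\mapsto z-(u_0,z)e\quad(z\in W).$$
Put $g=kE\Delta\in\SO(\tV)(\A_f)$. Then $\beta g(f+t_0e)=x+u_0$. More generally, $\beta gv=y+u$, where the components $y$ in $V$ and $u$ in $U$ are
\begin{equation}\label{yu}
u=\ell u_0+\beta u',\qquad y=\ell x+\beta\,k\bigl(w+(\beta\mu-\beta\ell t_0-(u_0,u'))e\bigr).
\end{equation}

Translate the relation by $g$, rescale by $\beta$ using \eqref{lin}, and pull back using \eqref{pull}. This gives
\begin{equation}\label{pulled}
\sum_{t\in\mathcal T}\ \sum_{u\in U(F)}Z\bigl(\beta^2t-Q(u),\psi_{t,u}\bigr)\in\C\cdot\cc,\qquad\psi_{t,u}(y)=\Phi_t\bigl((\beta g)^{-1}(y+u)\bigr).
\end{equation}
Now average over $K$. The term $(t,u)$ becomes either a multiple of $\cc$ or a sum of classes $[y]$, each weighted by the mean of $\psi_{t,u}$ on $Ky$. These means are bounded. By \eqref{yu}, the vectors $u$ and $y$ lie in fixed lattices, so there are $X^{O(1)}$ terms.

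\subsection{The terms of the relation}
Suppose that $Q(y)=\beta^2t-Q(u)$ is totally positive and that $\psi_{t,u}(y)\ne0$. Define $v$ by $\beta gv=y+u$. Then
\begin{equation}\label{ratio}
\frac{H(y)}{H(x)}=\frac{\Nm(t)\,\|y\|^2}{\Nm(t_0)\,\|x\|^2}\cdot\frac{\Nm(1-Q(u)/\beta^2t)}{\Nm(1-s/\beta^2t_0)}.
\end{equation}
In the second factor, the numerator lies in $(0,1]$ and the denominator is $1-d\delta+o(\delta)$. By \eqref{yu}, $y$ and $u$ are integral outside $\Sigma$. At $p\in\Sigma$ we have $y=\ell x+O(|D|_p)$ and $u=\ell u_0+O(|D|_p)$.

Fix a small $\varepsilon>0$, and take $D$ so divisible that these errors are negligible compared with $\varepsilon$. If $|\ell|_p\le\varepsilon$ for some $p\in\Sigma$, then \eqref{ratio} is at most $\frac12$.

Otherwise $u\ne0$ and $\|y\|_p=|\ell|_p\|x\|_p$ for all $p\in\Sigma$. The first factor in \eqref{ratio} is then $h(v)\Nm(t_0)^{-1}\prod_{p\notin\Sigma}\|y\|_p^2$, and $h(v)$ ranges over a fixed finite set. By \eqref{top}, the ratio \eqref{ratio} is at most a constant less than $1$, unless $h(v)=\Nm(t_0)$ and $y$ is primitive outside $\Sigma$. In that remaining situation the first factor is $1$, and there are two cases.

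\emph{Case $u\notin Fu_0$.} One of the forms \eqref{forms} is nonzero at $u$. By \eqref{yu}, its value lies in $\beta$ times a fixed fractional ideal, so it has a conjugate of size $\gg X^{1/2}$. Hence $\sigma_jQ(u)\gg X/b^2\gg X^{7/10}$ for some $j$. The numerator of the second factor is at most $1-c'X^{-3/10}$ for some $c'>0$, and \eqref{ratio} is at most $1-\delta$.

\emph{Case $u=\alpha u_0$.} Here $|\alpha|_p=|\ell|_p$ for $p\in\Sigma$, and $\alpha$ is integral elsewhere. The totally positive number $\vartheta=\alpha^2t_0/t$ therefore lies in a fixed fractional ideal, and $\Nm\vartheta\ge\Nm(t_0)/h(v)=1$. By the inequality of arithmetic and geometric means and by discreteness, either $\vartheta=1$ or $\tr\vartheta\ge d+c'$ for a fixed $c'>0$. By \eqref{size}, the numerator of the second factor is at most $\exp(-(1+o(1))\,\delta\tr\vartheta)$. So \eqref{ratio} is at most $1-c\delta$ unless $\vartheta=1$.

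If $\vartheta=1$, then $t=t_0$, since the square classes are distinct, and $u=\pm u_0$. Thus $Q(y)=Q(x)$, and $y=\pm x+O(|D|_p)$ for $p\in\Sigma$. It follows that $y\in\pm Kx$.

So every term has the required smaller height, except for a multiple of $[x]$. Since $\Phi_{t_0}$ is even, the coefficient of $[x]$ is twice the mean of $\psi_{t_0,u_0}$ on $Kx$. It remains to bound this mean from below. It is a product of a factor at $\Sigma$ and factors at the other primes.

For $p\notin\Sigma$, the lattice $\beta g(L_p\oplus M_p)$ contains $x+u_0+\beta^2L_p$. So the local mean is at least $|\beta|_p^{2\dim V}$.

At $\Sigma$, the equation $u=u_0$ says that $u'=\eta u_0$ and $\ell=1-\beta\eta$ for some $\eta$. The support of $\psi_{t_0,u_0}$ on the quadric through $x_\Sigma$ lies in $K_\Sigma x_\Sigma$. For $D$ sufficiently divisible, $\Phi_{t_0}(v)=\Phi^\flat(w+\eta u_0)$. By \eqref{yu}, the invariant measure there is $|\beta|_\Sigma^{\dim V-1}d\eta\,dw$. The mean is therefore
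$$|\beta|_\Sigma^{\dim V-1}\,I(u_0)\big/\mathrm{vol}(K_\Sigma x_\Sigma).$$
Thus the coefficient of $[x]$ has absolute value at least $X^{-O(1)}$. This proves Lemma~\ref{descent}.\qed

\section{Theta series and a bound for the rank}\label{s4}

Now $V$ is again arbitrary. Let $U_1=F^8$ with the sum of squares, and put $V_1=V\oplus U_1$. At every finite prime $U_1\simeq\mathbb H^4$, where $\mathbb H$ is the hyperbolic plane.

\subsection{The mixed model}
Let $Y$ be a quadratic space over $F_p$. A partial Fourier transform identifies $S(Y\oplus\mathbb H^2)$ with the Schwartz functions $\Phi:M_2(F_p)\to S(Y)$. We recall the standard formulas in this model \cite{MVW}.
\begin{itemize}
\item The metaplectic group acts by $(g\Phi)(X)=\omega_Y(g)\Phi(Xg)$.
\item The Levi factor $\GL_2$ of the stabilizer of an isotropic plane in $\mathbb H^2$ acts by left translations, up to scalars.
\item The unipotent radical of this stabilizer is a Heisenberg group, and it acts on each value $\Phi(X)$ separately. Its center acts by $z\mapsto\psi(z\det X)$. For invertible $X$, its action on $S(Y)$ is irreducible.
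\item Evaluation at $0\in Y\oplus\mathbb H^2$ becomes an integral over singular matrices $X$.
\end{itemize}
Let $S^\circ$ be the subspace of functions supported on $\GL_2(F_p)$. For a positive integer $N$, let $K_p(N)\subset\GL_2(O_p)$ be the principal congruence subgroup, and let $K_p'(N)=K_p(N)\cap\SL_2$.

\begin{lem}\label{cyclic}
Let $\ph_0\in S(Y)$ be nonzero and fixed by $K_p'(N)$. The span of the translates of $1_{K_p(N)}\otimes\ph_0$ under $\SO(Y\oplus\mathbb H^2)$ contains every $K_p'(N)$-fixed element of $S^\circ$.
\end{lem}

\begin{proof}
A fixed function supported on $K_p(N)$ is determined by its values at the matrices $\diag(a,1)$. So it amounts to a locally constant $S(Y)$-valued function of $a\in\det K_p(N)$. The center of the Heisenberg group lets us multiply by any locally constant scalar function of $a$. By irreducibility, the values of the Heisenberg translates at any given $a$ span $S(Y)$. A partition of unity now produces all fixed functions supported on $K_p(N)$. Left translation gives the others.
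\end{proof}

The next lemma is a form of the basis problem with prescribed local data.

\begin{lem}\label{basis}
For sufficiently divisible $N'$ there is $\ph^0=\otimes\ph^0_p\in S(U_1(\A_f))$, with $\ph_p^0\in S^\circ$ for $p\mid N'$ and $\ph_p^0=1_{O_p^8}$ otherwise, such that the series $\theta(\tau,h\ph^0)$, $h\in\mathrm O(U_1)(\A_f)$, span the space of cusp forms $S_4(\Gamma(N'))$.
\end{lem}

\begin{proof}
For $p\mid N'$ take $\ph^0_p=1_{K_p(N')}\otimes\ph'_p$, where $\ph_p'\in S(\mathbb H^2)$ is nonzero and fixed by $K_p'(N')$. The theta series have level $N'$. They are cuspidal because $S^\circ$ is stable under $\SL_2(F_p)$ and its elements vanish at $0$.

It remains to show that no nonzero cusp form is orthogonal to all of them. Equivalently, the theta lift $f\mapsto\theta(f)$ to $\mathrm O(U_1)$ is injective. Since $8>6$, we are in the convergent range of the Rallis inner product formula \cite{Ra}, \cite[\S2]{Li}. With the Gaussian at infinity, and up to a nonzero constant, it reads
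$$\langle\theta(f),\theta(f')\rangle=\int_{\SL_2(\A)}\langle\omega(g)\ph^0,\ph^0\rangle\,\overline{\langle gf,f'\rangle}\,dg.$$
Let $f$ be an eigenform of the Hecke operators prime to $N'$, and integrate one place at a time. At $p\mid N'$, the matrix coefficient of $\ph_p^0$ is a positive multiple of the characteristic function of $K_p'(N')$. At a real place, we get the square norm of the lowest matrix coefficient of the discrete series of weight $4$. The remaining primes give the absolutely convergent Euler product $L^{N'}(3,f,\mathrm{Ad})/\zeta_F^{N'}(4)\zeta_F^{N'}(6)$. So the integral is a nonzero multiple of $\overline{\langle f,f'\rangle}$. An orthogonal basis of eigenforms therefore has nonzero, mutually orthogonal lifts.
\end{proof}

\subsection{A test function}
Let $S_4$ be the space of cusp forms of parallel weight $4$ and all levels. For $\Gamma=\Gamma(N)$, put
$$\mathcal X=\{\,\xi\in\cS\otimes S_4\ \mid\ \xi|_4\gamma=\omega(\gamma)\xi\ \text{ for all }\gamma\in\Gamma\,\}.$$
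We use the mixed model for $V_{1,p}=Y_p\oplus\mathbb H^2$, where $Y_p=V_p\oplus\mathbb H^2$. Let $\ph_{0,p}$ be the characteristic function of a lattice in $Y_p$ with an orthogonal basis. For almost all $p$ we take the unimodular lattice that comes from a fixed lattice $L\oplus O^8$ in $V_1$. For sufficiently divisible $N$, define $\ph_1=\otimes\ph_{1,p}\in S(V_1(\A_f))$ by
\begin{equation}\label{ph1}
\ph_{1,p}=1_{K_p(N)}\otimes\ph_{0,p}\quad(p\mid N),\qquad\ph_{1,p}=1_{L_p\oplus O_p^8}=1_{M_2(O_p)}\otimes\ph_{0,p}\quad(p\nmid N).
\end{equation}
It is fixed by $\Gamma$.

\begin{prop}\label{gen}
For sufficiently divisible $N$, the following hold.

{\rm(i)} For all $\tau$ in a nonempty open set, the map $\xi\mapsto\xi(\tau)$ from $\mathcal X$ to $\cS$ is surjective.

{\rm(ii)} Every $\xi\in\mathcal X$ equals $(1\otimes\theta)(\Phi)$ for some $\Phi$ in the span of the $\SO(V_1)(\A_f)$-translates of $\ph_1$.
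\end{prop}

\begin{proof}
(i) Let $r(\tau)=\prod_j(\tau_j+i)^{-4}$. The sum of $|r|_4\gamma|$ over $\SL_2(O)$ converges locally uniformly. So for large $N$ we have $\sum_{1\ne\gamma\in\Gamma}|r|_4\gamma|<|r|$ on a fixed ball. For $\ph\in\cS$, the Poincar\'e series
$$\xi_\ph=\sum_{\gamma\in\Gamma}\omega(\gamma)^{-1}\ph\otimes r|_4\gamma$$
lies in $\mathcal X$. The operator $\ph\mapsto\xi_\ph(\tau)$ preserves every finite dimensional $\Gamma$-stable subspace. Since $\omega$ is unitary, for $\tau$ in the ball it differs from the scalar $r(\tau)$ by an operator of norm less than $|r(\tau)|$. Hence it is invertible on each such subspace.

(ii) Each $\ph_{1,p}$ is fixed by a reflection. So the span in question, call it $\mathcal Y$, is stable under $\mathrm O(V_1)(\A_f)$.

Write $\xi=\sum\ph_i\otimes f_i$. Choose a multiple $N'$ of $N$ such that the $f_i$ have level $N'$ and the $\ph_i$ have factor $1_{L_p}$ at every $p\nmid N'$. By Lemma~\ref{basis}, $\xi=(1\otimes\theta)(\Phi)$, where $\Phi$ is a linear combination of functions $\ph_i\otimes h\ph^0$. Since $\xi\in\mathcal X$, we may replace $\Phi$ by its average over $\prod K_p'(N)$, the closure of $\Gamma$.

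Averaging commutes with $h$, so it suffices to show that the average of $\ph_i\otimes\ph^0$ lies in $\mathcal Y$. This average is a sum of pure tensors. Their factors equal $\ph_{1,p}$ for $p\nmid N'$, and are $K_p'(N)$-fixed elements of $S^\circ$ for $p\mid N'$. So Lemma~\ref{cyclic} applies. At primes $p\nmid N$, we first use the center of the Heisenberg group to cut $1_{M_2(O_p)}$ down to $1_{\GL_2(O_p)}$.
\end{proof}

For a system $\Theta$ and $\xi\in\mathcal X$, put $\langle\Theta,\xi\rangle(\tau)=\Theta(\tau,\xi(\tau))$. Directly from the definitions,
\begin{equation}\label{pair}
\langle\Theta|\gamma,\xi\rangle=\langle\Theta,\xi\rangle|_{\kappa+4}\gamma\qquad(\gamma\in\Gamma).
\end{equation}

\begin{prop}\label{rank}
Suppose that the conclusions of Proposition~\ref{finite} hold for $V_1$. Let $\Theta=\lambda\circ\phi_1$ for a linear functional $\lambda$ on $\CH^{d_+}(S)$. Then the spaces
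$$\cE_\tau=\mathrm{span}\{(\Theta|\gamma)(\tau)\mid\gamma\in\SL_2(F)\}\subset\cS^*$$
have bounded dimension.
\end{prop}

\begin{proof}
By Lemma~\ref{cancel}, $\Theta$ converges. The coefficients of $\phi_1(\tau,\ph_1)$ span a finite dimensional space. So its images under all linear functionals form a finite dimensional space $\mathcal N$ of functions. By Proposition~\ref{gen}(ii) and \eqref{pull}, $\langle\Theta,\xi\rangle\in\mathcal N$ for all $\xi\in\mathcal X$.

By \eqref{pair}, the functionals $(\Theta|\gamma)(\tau)$ with $\gamma\in\Gamma$ all vanish on $\{\xi(\tau)\mid\langle\Theta,\xi\rangle=0\}$. For $\tau$ as in Proposition~\ref{gen}(i), this subspace has codimension at most $\dim\mathcal N$. So these functionals span a space of dimension at most $\dim\mathcal N$. The bound extends to all $\tau$, because minors are holomorphic.

Finally, $\Gamma$ has finitely many cusps and is commensurable with its conjugates. Hence $\SL_2(F)$ is a finite union of sets $B(F)\Gamma\gamma'$. Each contributes at most $\dim\mathcal N$ to $\dim\cE_\tau$.
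\end{proof}

\section{Systems of finite rank}\label{s5}

\begin{prop}\label{rigid}
A $B(F)$-invariant system $\Theta$ for which the spaces $\cE_\tau$ have bounded dimension is quasimodular.
\end{prop}

The main step plays translations against a dilation. This is in the spirit of the rigidity theorems for consistent Mahler equations in \cite{AB} and \cite{SS}.

\begin{proof}
Let $r$ be the maximal dimension; we may assume $r>0$. It is attained on an open set that is stable under the dense subgroup $\SL_2(F)$ of $\SL_2(\R)^d$, hence everywhere. So $\cE$ is an equivariant holomorphic vector bundle of rank $r$, with local frames among the $\Theta|\gamma$. The elements of $\cS$ are sections of its dual, and they generate it.

\emph{Step 1: a frame at the cusp.} Choose $\ph_1,\dots,\ph_r\in\cS$ whose wedge product is a nonzero section of $\det\cE^*$. Its divisor is invariant under a congruence subgroup. Since $d\ge2$, the theorems of Remmert-Stein and Chow show that it is algebraic on the Baily-Borel compactification. Hence it is dominated by the divisor of a nonzero modular form $g$.

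Multiply the meromorphic frame dual to the $\ph_j$ by $g$. This gives holomorphic sections $\Psi_1,\dots,\Psi_r$ of $\cE$. For every $\ph$, the function $\Psi_i(\ph)$ is a modular form for any congruence subgroup that fixes $g$, $\ph$ and the $\ph_j$.

Let $\cS'\subset\cS$ consist of the functions supported in a fixed compact open set that contains the supports of the $\ph_j$. It is stable under all $n(b)$. For $b$ in some lattice $\mathfrak b\subset F$, the element $n(b)$ fixes $\cS'$ and $g$. So, for $\ph'_j\in\cS'$, the modular form
$$\Delta(\ph_1',\dots,\ph_r')=\det\bigl(\Psi_i(\ph'_j)\bigr)$$
has exponents in the set $\Lambda_+$ of totally nonnegative elements of the lattice dual to $\mathfrak b$.

Choose $y_j>0$ such that $v(s)=\sum y_j\sigma_j(s)$ is injective on $F$. We compute in the field of formal series $\sum c_sq^s$ whose exponents lie in some lattice, with finitely many exponents below each value of $v$. Let $s_0$ be the exponent of least $v$ that occurs in any of the above determinants. Choose the $\ph'_j$ so that it occurs in $\Delta_0=\Delta(\ph_1',\dots,\ph_r')$.

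Let $\mathsf M$ be the monoid generated by the elements $s-s_0$ with $s\in\Lambda_+$ and $v(s)\ge v(s_0)$. Its elements satisfy $|\sigma_js|\ll v(s)$. Let $R$ be the local ring of series with exponents in $\mathsf M$. Let $\epsilon$ be the meromorphic frame of $\cE$ dual to the $\ph_j'$, written as a column. By Cramer's rule, $\epsilon_i(\ph)\in R$ for all $\ph\in\cS'$.

\emph{Step 2: translations.} Write $\epsilon|n(b)=J(b)\epsilon$, and put $X^b(\tau)=X(\tau+b)$. By Step 1, $J(b)\in\GL_r(R)$. Moreover $J(b+b')=J(b)^{b'}J(b')$, and $J$ is trivial on $\mathfrak b$. The constant term of $J$ is a representation of the torsion abelian group $F/\mathfrak b$.

Finite dimensional complex representations of this group are diagonalizable and have $H^1=0$. The nonconstant term of $J$ of least $v$ defines a cocycle in such a representation, so it can be removed by a change of frame. Continuing in this way, we find $P\in\GL_r(R)$ with
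\begin{equation}\label{gauge}
P^bJ(b)P^{-1}=J_0(b)=\diag(\chi_1(b),\dots,\chi_r(b)),
\end{equation}
where the $\chi_i$ are characters of $F$.

Write $\epsilon|m(2)=A\epsilon$. The entries of $A$ are quotients of modular forms. Put $C=P(4\tau)AP^{-1}$. The identity $m(2)n(b)=n(4b)m(2)$ gives
$$C^b=J_0(4b)\,C\,J_0(b)^{-1}.$$
So each nonzero entry $C_{ij}$ is a multiple of a monomial $q^s$, and $\chi_i^4\chi_j^{-1}$ is the character $b\mapsto e^{2\pi i\tr(sb)}$. The images of the $\chi_i$ in the $\Q$-vector space $\mathrm{Hom}(F,\C^\times)/F$ thus form a finite set stable under multiplication by $4$. They are therefore zero. That is, $\chi_i(b)=e^{2\pi i\tr(s_ib)}$ with $s_i\in F$.

\emph{Step 3: convergence.} We have $P=\mathcal LP$, where $\mathcal LX=C^{-1}X(4\tau)A$. Put $\|\sum X_sq^s\|=\sum\|X_s\|e^{-2\pi Tv(s)}$, with $T$ so large that $\|A\|$ is finite. The matrix $C^{-1}$ also has monomial entries, so its norm is finite.

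Suppose that all exponents of $X$ have $v\ge k$. Then $\|X(4\tau)\|\le e^{-6\pi Tk}\|X\|$. So for large $k$ we have $\|\mathcal LX\|\le\frac12\|X\|$, and $\mathcal L$ raises the least value of $v$ by at least $1$.

Write $P=P_0+P_1$, where $P_0$ collects the finitely many terms with $v<k$. Then $X=P_1-\mathcal LP_1=\mathcal LP_0-P_0$ has finite norm, and its exponents have $v\ge k$. Hence $P_1=\sum_{j\ge0}\mathcal L^jX$ has finite norm.

It follows that $P$ and $\Delta_0$ are holomorphic and invertible on some tube $\R^d+i\mathcal V$, where $\mathcal V$ is a ball far out in the direction $(y_j)$. By \eqref{gauge}, the sections $q^{-s_i}(P\epsilon)_i$ form a holomorphic frame of $\cE$ on this tube, and they are invariant under every $n(b)$.

\emph{Step 4: a global frame.} A holomorphic function that is invariant under a dense group of real translations is locally constant. So the translation invariant sections of $\cE$ over tubes form a sheaf on $\R_{>0}^d$ which is constant of rank $r$ on $\mathcal V$. The elements $m(a)$ act on this sheaf, and the sets $a^2\mathcal V$ cover $\R^d_{>0}$. So the sheaf is locally constant, hence constant.

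We obtain a global frame $f$ of $\cE$ with $f|n(b)=f$, on which each $m(a)$ acts by a constant matrix.

\emph{Step 5: conclusion.} Let $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and write $\Theta|w=\sum u_i(\tau)f_i$. This section is fixed by every $m(a)$. So the span of the $u_i$ is stable under $\tau\mapsto a^2\tau$, and by density under all of $\R_{>0}^d$. Hence, for each $j$, the $u_i$ are killed by a nonzero polynomial in $\tau_j\,\partial/\partial\tau_j$.

The system $\Theta|\gamma$ depends only on the coset $B(F)\gamma$, that is, on a point $x\in\mathbb P^1(F)$. We call it $\Theta_x$, and normalize the coordinate so that
$$\Theta_\infty=\Theta,\qquad\Theta_x=\Theta|w\,n(x)=\sum_i u_i(\tau+x)f_i\quad(x\in F).$$
For fixed $\tau$, the map $x\mapsto\Theta_x(\tau)\in\cE_\tau$ thus extends real analytically to $\R^d$. By equivariance, it extends to every $\SL_2(F)$-translate of $\R^d$ in $\mathbb P^1(\R)^d$. These translates cover $\mathbb P^1(\R)^d$, and the extensions agree because $\mathbb P^1(F)$ is dense.

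Consequently, as a function of one variable $\tau_j$, each $u_i$ agrees along a horizontal half-line with a convergent power series in $1/\tau_j$. The differential equation allows only finitely many exponents in this series. So $u_i$ is a polynomial of bounded degree in each $1/\tau_j$, hence a polynomial in all of them. We obtain
$$\Theta_x=\sum_\nu\Theta^{(\nu)}\prod_j(\tau_j+x_j)^{-\nu_j}$$
for $x\in F$, and by continuity for $x=\infty$. Since $(\tau_j+x_j)^{-1}=c_j/(c_j\tau_j+d_j)$, this is \eqref{qm}.
\end{proof}

\section{Passing to higher genus}\label{s6}

\begin{prop}\label{higher}
If $\phi_1$ is modular for $V$, then $\phi_n$ is modular for $1\le n\le m$.
\end{prop}

The transformation law comes from Zhang's induction \cite{Zh}, \cite{YZZ}, \cite[\S4]{Ma}. For convergence we adapt Pollack's method \cite{Po}, which combines a quantitative Sturm bound with reduction theory. Fix finite id\`eles $a_i$ representing the ideal classes of $F$.

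\begin{lem}\label{sturm}
Let $\Xi$ be a modular system of weight $\kappa'>0$ on a smooth unitary representation $\omega$ of the metaplectic cover of $\SL_2(\A_f)$. Let $\rho$ be a finite dimensional subspace that is stable under the preimage of $\SL_2(\hat O)$. Write $f_i=\sum_t\Xi_{t,i}q^t$ for the $\rho^*$-valued function $\Xi\circ\omega(m(a_i))$. Then
$$\|\Xi_{t,i}\|\le C(1+\tr t)^C\sum_{i'}\sum_{\tr t'\le C}\|\Xi_{t',i'}\|,$$
where $C$ depends only on $F$, $\kappa'$ and the $a_i$.
\end{lem}

\begin{proof}
Let $M(y)$ be the supremum of $\|f_i(\tau)\|$ over all $i$ and all $\tau$ with every $\mathrm{Im}\,\tau_j\ge y$. It is finite by Koecher's principle.

Reduction theory gives $y_0>0$ with the following property. For all $i$ and $\tau$ there are $i'$ and $\gamma\in\SL_2(F)\cap m(a_{i'})\SL_2(\hat O)m(a_i)^{-1}$ such that every $\mathrm{Im}(\gamma\tau)_j\ge2y_0$. Then $\|f_i(\tau)\|=|j(\gamma,\tau)|^{-\kappa'}\|f_{i'}(\gamma\tau)\|$. The entries of $\gamma$ have bounded denominators, so
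\begin{equation}\label{My}
M(y)\ll\max(1,y^{-d\kappa'})\,M(2y_0).
\end{equation}

Let $\mathbf 1=(1,\dots,1)$. We have $f_i(\tau+iy_0\mathbf 1)=\int_\R f_i(\tau+x\mathbf 1)k(x)\,dx$, where $k$ is the Poisson kernel. Approximate $k$ in $L^1$, within $\varepsilon<1$, by a function whose Fourier transform is supported in $[-C,C]$. This gives
$$M(2y_0)\le2\sum_{i'}\sum_{\tr t'\le C}\|\Xi_{t',i'}\|+\varepsilon M(y_0).$$
For small $\varepsilon$, the last term can be absorbed by \eqref{My}. Finally, $\|\Xi_{t,i}\|\le e^{2\pi}M(1/(1+\tr t))$, and we apply \eqref{My} again.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{higher}]
Fix a functional $\lambda$ and a lattice $L$ with $Q(L)\subset O$. Let $L^\vee$ be its dual with respect to the inverse different. Fix a neat $K$ that stabilizes $L$ and acts trivially on $L^\vee/L$.

\emph{Fourier-Jacobi coefficients.} Let $T_2$ be totally positive definite of size $n-1$, and let $W=(F^{n-1},T_2)$. For $K$-invariant $\ph$ and $b\in W(\A_f)$, put
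$$c_t(\ph,b)=\lambda\,Z\bigl(\diag(t,T_2),\ (x_1,y)\mapsto\ph(x_1+yb,y)\bigr).$$
We may assume that $T_2=Q(y_0)$ for some $y_0$, since otherwise everything vanishes. Then $V=V'\oplus W$, and $\phi_1$ is modular for $V'$ by Lemma~\ref{cancel}. By \eqref{push}, the series $\sum_tc_t(\ph,b)q^t$ is a finite sum of modular systems for $V'$, applied to the first factor of
$$\ph(h^{-1}\cdot,h^{-1}y_0)\in S(V'(\A_f))\otimes S(W(\A_f)),$$
with the second factor evaluated at $b$. Hence
\begin{equation}\label{Xi}
\Xi(\tau,\ph\otimes\bar\eta)=\int_{W(\A_f)}\sum_tc_t(\ph,b)\,q^t\ \overline{\eta(b)}\,db
\end{equation}
is a modular system of weight $\kappa-\frac{n-1}2$ on $S(V(\A_f)^n)^K\otimes\overline{S(W(\A_f))}$. Here the metaplectic group acts on $\ph$ through its first variable.

\emph{Growth.} For totally positive definite $T$ and $g\in\GL_n(\A_f)$, put
$$A(T,g)=\max_\ph|\lambda Z(T,\ph(\cdot\,g))|,\qquad H(T,g)=\Nm(\det T)\,|\det g|^{-2},$$
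where $\ph$ runs over the characteristic functions of the cosets in $(L^\vee/L)^n$. By \eqref{lin}, both numbers depend only on the isometry class of the lattice $\Lambda=F^n\cap g\hat O^n$ with the form $T$. We consider only pairs with $A(T,g)\ne0$. For these, $T[g]$ has bounded denominators. So $H\gg1$, and there are finitely many classes of bounded height.

We prove that $A(T,g)\ll H(T,g)^{O(1)}$ for every $\lambda$, by induction on $n$. For $n=1$ this follows from Lemma~\ref{sturm}. Let $n\ge2$ and $H=H(T,g)$. Minkowski's theorem, applied to the dual of $\Lambda$, gives a saturated sublattice $\Lambda_2$ of rank $n-1$ and height $H_2\ll H^{1-1/n}$. So we may assume that
$$T=\diag(t,T_2),\qquad g=g_{i,b}=\begin{pmatrix}a_i&0\\b&g_2\end{pmatrix},\qquad\tr t\ll H,$$
where $(T_2,g_2)$ corresponds to $\Lambda_2$.

Fix $N_0$ with $N_0L^\vee\subset L$, and put $\Lambda'=N_0\Lambda_2\subset W$. Then $Q(\Lambda')\subset O$. Let $\rho$ be spanned by the functions $\ph(x_1,yg_2)\otimes\bar\eta$, where $\ph$ is as above and $\eta$ is the characteristic function of a coset in $\Lambda'^\vee/\Lambda'$. This space is stable under the preimage of $\SL_2(\hat O)$, and $\dim\rho\ll H_2$.

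As a function of $b$, the number $\lambda Z(\diag(t',T_2),\ph(\cdot\,g_{i',b}))$ is invariant under $\Lambda'$ and supported on $\Lambda'^\vee$. Indeed, any contributing $(x_1,y)$ has $y\Lambda'\subset\hat L$ and $x_1\perp y$. Up to a common factor and bounded factors, these numbers are therefore the coordinates of the coefficient $\Xi_{t',i'}$ of \eqref{Xi}.

We apply Lemma~\ref{sturm}. The relevant $t'$ lie in a fractional ideal of norm $\gg H_2^{-1}$, so $O(H_2)$ of them have bounded trace. Those with $t'\ne0$ give pairs of height $\ll H_2$. For $t'=0$ we get
$$\lambda\bigl(\cc\cdot Z(T_2,\ y\mapsto\ph(yb,yg_2))\bigr).$$
This is a quantity of genus $n-1$ for the functional $\lambda(\cc\,\cdot)$ and the lattice generated by $\Lambda_2$ and $b$, whose height is at most $H_2$. By induction it is $\ll H^{O(1)}$.

So the maximum $\mathcal M(H)$ of $A$ over heights at most $H$ satisfies, for large $H$,
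$$\mathcal M(H)\le H^{C}\bigl(1+\mathcal M(CH^{1-1/n})\bigr).$$
Iteration gives $\mathcal M(H)\ll H^{O(1)}$. A singular $T$ of rank $r$ gives a quantity of genus $r$, whose height is at most the norm of a nonzero principal $r\times r$ minor of $T$. Hence all coefficients of $\lambda\circ\phi_n(\tau,\ph)$ grow polynomially. As $L$ is arbitrary, the series converges for every $\ph$.

\emph{Transformation law.} Invariance under the Siegel parabolic follows from the first property in Section~\ref{s2}. For $T_2$ definite, the Fourier-Jacobi coefficient of index $T_2$ is
$$\sum_{b\in W(F)}\sum_tc_t(\ph,b)\,q^{\,t+T_2[b]}\exp\bigl(4\pi i\tr({}^tb\,T_2z)\bigr).$$
By the above, it is a sum of products of modular systems for $V'$ with Jacobi theta series for $W$. So it transforms correctly under the copy of $\SL_2(F)$ acting in the first variable. By \eqref{lin}, a singular $T_2$ reduces to the same statement in smaller genus. This copy of $\SL_2(F)$ and the Siegel parabolic generate $\Sp_n(F)$.
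\end{proof}

\section{Proofs of the main results}\label{s7}

By the Hasse-Minkowski theorem,
$$\tV\simeq V\oplus U_1\oplus U_2=V_1\oplus U_2,$$
where $U_2$ is totally positive of dimension at least $6$.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Apply Proposition~\ref{finite} to $V_1$, and then Propositions~\ref{rank} and~\ref{rigid} to $V$. This proves (i).

Suppose that $m\le2$. Let $\Theta=\lambda\circ\phi_1$ and $f=\Theta(\ph)$, and suppose that $\nu\ne0$ is maximal with $f^{(\nu)}\neq0$. Then the weight of $f^{(\nu)}$ has a component $\le0$, so all its components vanish. This is impossible for $\kappa=\frac32$.

For $\kappa=2$, the function $f^*=\sum_\nu f^{(\nu)}\prod_j(2i\,\mathrm{Im}\,\tau_j)^{-\nu_j}$ is a nearly holomorphic modular form of weight $2$. For $F\ne\Q$, every nearly holomorphic form is a sum of Maass-Shimura derivatives of holomorphic forms \cite[Theorem~5.2]{Sh}. The only holomorphic forms of lower weight available here are the constants, and their derivatives vanish. So $f^*$ is holomorphic, a contradiction.

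Hence $\Theta^{(\nu)}=0$ for $\nu\ne0$, and $\phi_1$ is modular. Proposition~\ref{higher} gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\ph_2$ be the characteristic function of a lattice in $U_2$. Take $N$ as in Proposition~\ref{gen}, divisible by $4$ and such that $\Gamma=\Gamma(N)$ fixes $\ph_2$. Put $\tilde\ph=\ph_1\otimes\ph_2$, with $\ph_1$ as in \eqref{ph1}.

Since $-1\notin K_p(N)$ for $p\mid N$, the even part $\tilde\ph^+$ of $\tilde\ph$ is nonzero. The image of its support under $Q$ contains a nonempty open subset of $\A_f$. So it contains totally positive elements of $F$ in infinitely many square classes. Choose more than $\dim M_{\tilde\kappa}(\Gamma)$ of them, in distinct classes. Some nonzero family $(c_t)$ supported on these elements annihilates $M_{\tilde\kappa}(\Gamma)$.

Take $X_0$ larger than their traces. Enlarge it so that a quasimodular form of weight $\tilde\kappa$ for $\Gamma$ is determined by its coefficients with $\tr t\le X_0$.

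Now assume \eqref{test}. Since $Z(t,\tilde\ph)=Z(t,\tilde\ph^+)$, the family $(c_t)$ gives a special relation. By Theorem~\ref{thmA}(i), every $\Theta=\lambda\circ\phi_1$ for $V$ is quasimodular. For $\xi\in\mathcal X$, the function
$$f=\langle\Theta,\xi\rangle\,\theta(\tau,\ph_2)$$
is then quasimodular of weight $\tilde\kappa$ for $\Gamma$, by \eqref{pair}. By Proposition~\ref{gen}(ii) and \eqref{pull}, it is the image of $\phi_1(\tau,\tilde\ph)$ under a linear functional. So by \eqref{test} its coefficients with $\tr t\le X_0$ are those of a modular form. By the choice of $X_0$, $f$ is modular.

Cancel $\theta(\tau,\ph_2)$ and apply \eqref{pair}. We get $\langle\Theta|\gamma-\Theta,\xi\rangle=0$ for all $\gamma\in\Gamma$ and $\xi\in\mathcal X$. By Proposition~\ref{gen}(i), $\Theta$ is $\Gamma$-invariant. The groups $\Gamma$ and $B(F)$ generate $\SL_2(F)$, so $\phi_1$ is modular. Proposition~\ref{higher} completes the proof.
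\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (ii) and the `if' part of (i) follow from Theorem~\ref{thmA}. Conversely, suppose that $\phi_1$ is quasimodular for $\tV$, and let $\Phi$ be the characteristic function of a lattice. All the series $\lambda\circ\phi_1(\tau,\Phi)$ lie in one finite dimensional space. So the classes $Z(t,\Phi)$ span a finite dimensional space. Letting $t$ run over infinitely many square classes represented by the lattice, we obtain a special relation.
\end{proof}

\end{document}
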